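\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calR}{\mathcal{R}}
\newcommand{\calT}{\mathcal{T}}
\newcommand{\calZ}{\mathcal{Z}}
\newcommand{\Mod}{\mathcal{M}_{\mathcal{C}}}
\newcommand{\m}{\mathbf{m}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Spec}{Spec}

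\theoremstyle{plain}
\newtheorem{thmintro}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem*{rk}{Remark}

\title{Ergodicity of the mapping class group on unitary representations of the fundamental group of a punctured sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We decide Goldman's ergodicity conjecture for the unitary groups, in every rank and for all conjugacy classes at the punctures. On the moduli space of irreducible unitary representations of a punctured sphere, the pure mapping class group acts either trivially or in a weakly mixing way. In positive dimension, the action is trivial exactly when Katz's algorithm, applied to the multiplicities of the eigenvalues, leaves at most three non-central classes. This can happen although no class is central. In positive genus the action is always weakly mixing. For an arbitrary simply connected compact group, we prove weak mixing on spheres with at least four punctures and regular conjugacy classes. The proof combines a plurisubharmonic function on Teichm\"uller space with the flows of the quadratic Hitchin Hamiltonians.
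\end{abstract}

\section{Introduction}

Let $\pi=\langle g_1,\dots,g_l\mid g_1\cdots g_l=1\rangle$ be the fundamental group of a sphere with $l\geq3$ punctures, and fix conjugacy classes $\calC_1,\dots,\calC_l\subset U(n)$. The solutions of
$$u_1\cdots u_l=1,\qquad u_j\in\calC_j,$$
taken up to simultaneous conjugation, form the moduli space $\Mod$. It is known when this space is non-empty \cite{AW,Be}. The irreducible solutions form a connected symplectic manifold $M\subset\Mod$ of finite volume. Schaffhauser \cite{Sch} showed that the solutions which factor as $u_j=\sigma_j\sigma_{j+1}$, where the $\sigma_j$ are Lagrangian involutions of $\C^n$, are the fixed points of an anti-symplectic involution $\hat\beta$ of $\Mod$ (see also \cite{FW}).

The manifold $M$ is attached to the punctured sphere, but $\hat\beta$ is attached to the generators $g_j$. Composing the involutions that come from different systems of generators, one obtains the action of the pure mapping class group $\Gamma$ (see subsection \ref{lagr}). This raises two questions. Does $\hat\beta$ really depend on the generators? And which measurable functions of $(u_1,\dots,u_l)$ do not?

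The second question makes sense for a surface of any genus $g$ and for any compact connected Lie group $U$. Goldman \cite{Go} conjectured that $\Gamma$ acts ergodically on the components of these moduli spaces, and proved it when $U$ is locally a product of copies of $SU(2)$ and $U(1)$ (see also \cite{GX}). Pickrell and Xia \cite{PX1,PX2} proved the conjecture for $g\geq2$, and for almost every boundary class on the one-holed torus. Goldman, Lawton and Xia \cite{GLX} treated all classes of $SU(3)$ on the one-holed torus. We refer to \cite{CMS} for a recent survey, and to \cite{Ba} for subgroups of $\Gamma$. These results in higher rank all make use of a handle, and we know of no general result in genus zero beyond rank two. Some exceptions must be expected there: $\Gamma$ is trivial for $l=3$, while $M$ can have positive dimension as soon as $n\geq3$.

We answer both questions for every $n$, $l$ and $\calC$. The answer depends only on the \emph{type} $\m=(m_{j,a})$ of $\calC$, whose $j$-th row lists the multiplicities of the eigenvalues of $\calC_j$. Call a row \emph{central} if it has a single entry, and set
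$$\delta(\m)=\sum_{j=1}^l\max_a m_{j,a}-(l-2)n.$$
Consider the following numerical form of Katz's algorithm \cite{Ka}. As long as $\delta>0$ and at least four rows are non-central, subtract $\delta$ from $n$ and from one largest entry of each row, and discard the zeros. We shall see that no negative entry appears when $\dim M>0$. We say that $\m$ is a \emph{three-point type} if the algorithm stops with at most three non-central rows.

\begin{thmintro}\label{A}
Let $\calC_1,\dots,\calC_l\subset U(n)$ be conjugacy classes such that $M$ is non-empty and of positive dimension.
\begin{enumerate}
\item[(i)] If $\m$ is a three-point type, then $\Gamma$ acts trivially on $M$.
\item[(ii)] Otherwise, the action on $M$ of every subgroup of finite index in $\Gamma$ is weakly mixing, and in particular ergodic.
\end{enumerate}
Case (ii) holds whenever at least four classes are non-central and, in addition, either $\delta(\m)\leq0$ or one of the classes has $n$ distinct eigenvalues.
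\end{thmintro}

Weak mixing means that the diagonal action on $M\times M$ is ergodic. Theorem \ref{A} will be proved in subsection \ref{dichotomy}, where we also deal with reducible representations and exhibit four non-central classes of $U(6)$ that fall under case (i). Case (i) is to be expected from the compatibility of middle convolution with braids and with isomonodromy \cite{DR,HF}. The main point is that there is no other obstruction to ergodicity.

For a surface of genus $g$ with $l\geq1$ punctures and a compact connected group $U$, let $M\subset\Mod$ be the set of classes of representations whose centralizer is the center of $U$. We always assume that it is non-empty.

\begin{thmintro}\label{B}
The action on $M$ of every subgroup of finite index in $\Gamma$ is weakly mixing in each of the following cases:
\begin{enumerate}
\item[(i)] $g\geq1$, $U$ is $U(n)$ or $SU(n)$, and the classes $\calC_j$ are arbitrary;
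\item[(ii)] $g=0$, $l\geq4$, $U$ is simply connected, and the classes $\calC_j$ are regular.
\end{enumerate}
\end{thmintro}

The two parts will be proved in subsections \ref{flows} and \ref{general}. The new case of ergodicity in (i) is $g=1$.

The idea is to replace Dehn twists by deformations of the complex structure of the surface. Each complex structure gives a Laplacian $\Delta_\tau$ on $M$. If $f$ is invariant, then $\|f\|^2-\langle(1+\Delta_\tau)^{-1}f,f\rangle$ turns out to be a bounded plurisubharmonic function on the moduli space of pointed curves. It is therefore constant, and this has the following consequence, valid for all compact groups (theorem \ref{stationary}).

\begin{thmintro}\label{Cthm}
Let $U$ be a compact connected Lie group and let $\Gamma'\subset\Gamma$ have finite index. Every $\Gamma'$-invariant element of $L^2(M)$ is a limit of smooth $\Gamma'$-invariant functions with the following property: for every complex structure on the surface, their differential, seen as a Higgs field, is pointwise orthogonal to all Higgs fields.
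\end{thmintro}

Such functions are constant along the flows of the quadratic Hitchin Hamiltonians. These flows are linear on Jacobians of spectral curves, and we prove that for $U(n)$ they are either trivial or dense in almost every Jacobian. The difficulty in genus zero is that the general spectral curve may be reducible and non-reduced. We get around it by deforming the residues of the Higgs fields.

Several ingredients come from earlier work. The link between variations of complex structure and quadratic Hitchin Hamiltonians goes back to Hitchin \cite{Hi} (see also \cite{Ch,LL}), and the variation of Hodge norms was brought into dynamics by Forni \cite{Fo}. Our plurisubharmonicity statement is in the spirit of \cite{Ber,To}. Spectral curves are used as in \cite{BNR}. Their description on blown-up ruled surfaces appears in \cite{DDP,Lee}, and our monodromy argument adapts a classical one on correspondences of hyperplane sections (see \cite{CG}).

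Section \ref{background} recalls the Hodge norm on $M$ and computes its variation. Section \ref{invariant} proves theorem \ref{Cthm}. Section \ref{spectral} describes the spectral curves, and section \ref{main} proves theorems \ref{A} and \ref{B}.

\section{Background on the moduli space and its Hodge norms}\label{background}

Let $\Sigma=C\setminus D$, where $C$ is a closed oriented surface of genus $g$ and $D=\{s_1,\dots,s_l\}$, with $l\geq1$ and $2g-2+l>0$. Let $U$ be a compact connected Lie group. Fix an invariant scalar product $\langle\,,\rangle$ on its Lie algebra $\mathfrak u$, and extend it $\C$-bilinearly. The tangent space to $M$ at $\rho$ is
$$H_\rho=\mathrm{im}\big(H^1_c(\Sigma,\mathfrak u_\rho)\to H^1(\Sigma,\mathfrak u_\rho)\big),$$
and the symplectic form is $\omega(v,v')=\int_\Sigma\langle v\wedge v'\rangle$. The manifold $M$ is the open stratum of a compact symplectic quotient, so its volume is finite \cite{GHJW,SL}. It is connected if $U=U(n)$ or if $U$ is simply connected \cite{MS,AMM,SL}. All integrals on $M$ are taken with respect to the symplectic volume.

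Let $\calT$ be the Teichm\"uller space of $(C,D)$. A complex structure $\tau$ identifies $H_\rho$ with the space of square-integrable harmonic $1$-forms \cite{Zu}, so that
$$H_\rho\otimes\C=H^{1,0}\oplus H^{0,1}.$$
The elements of $H^{1,0}$ are called \emph{Higgs fields}. We give $H^{1,0}$ the Hermitian product $(\phi,\psi)=i\int\langle\phi\wedge\bar\psi\rangle$, and set $|v|_\tau=|v^{1,0}|$ for $v\in H_\rho$. This is a K\"ahler metric on $M$. Up to a constant, its volume form is the symplectic one, which does not depend on $\tau$.

A Beltrami differential $\mu$ will always be smooth, with compact support in $\Sigma$. These represent all tangent vectors to $\calT$. Let $\Pi$ be the orthogonal projection of square-integrable $(0,1)$-forms onto $H^{0,1}$, and define an anti-linear endomorphism of $H^{1,0}$ by
$$\Theta_\mu\phi=\overline{\Pi(\mu\phi)}.$$
Up to a non-zero constant, $(\Theta_\mu\phi,\psi)$ is the conjugate of $\int\mu\langle\phi,\psi\rangle$, where $\langle\phi,\psi\rangle$ is a quadratic differential. In particular $(\Theta_\mu\phi,\psi)=(\Theta_\mu\psi,\phi)$.

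\begin{lem}\label{expansion}
Let $\tau_t$ be the complex structure whose $(1,0)$-forms are the $\alpha+t\mu\alpha$, with $\alpha$ of type $(1,0)$ for $\tau$. The quadratic form $|\cdot|^2_{\tau_t}$ is a power series in $t,\bar t$, convergent near $0$ in operator norm, uniformly in $\rho$. For $v=\phi+\bar\phi$,
$$|v|^2_{\tau_t}=|\phi|^2-2\re\big(\bar t\,(\Theta_\mu\phi,\phi)\big)+2|t|^2|\Theta_\mu\phi|^2+\re\big(t^2\kappa(v)\big)+O(|t|^3|\phi|^2),$$
where $\kappa$ is a complex-valued quadratic form. The convergence statement also holds for families $\sum t_i\mu_i$.
\end{lem}

\begin{proof}
The square-integrable $(0,1)$-forms are the orthogonal sum of $H^{0,1}$ and of the closure of the forms $\bar\partial s$, with $s$ compactly supported. By Stokes' formula, $\|\partial s\|=\|\bar\partial s\|$. Hence there is an operator $T$ of norm at most $1$ that vanishes on $H^{0,1}$ and sends $\bar\partial s$ to $\partial s$.

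The closed square-integrable forms are the $a+T\eta+\eta$, with $a\in H^{1,0}$ and $\eta$ of type $(0,1)$. Such a form has class $a+\Pi\eta$, and it has type $(1,0)$ for $\tau_t$ if and only if $\eta=t\mu(a+T\eta)$. So $H^{1,0}_{\tau_t}$ is the graph of
$$Z_t=\Pi(1-t\mu T)^{-1}t\mu:H^{1,0}\to H^{0,1}.$$
Write $v=2\re(a+Z_ta)$, that is, $\phi=a+\overline{Z_ta}$. Since the Hermitian product is given by the cup product, $|v|^2_{\tau_t}=|a|^2-|\overline{Z_ta}|^2$. The convergence of the Neumann series involved depends only on $\sup|\mu|$. Finally,
$$a=\phi-\bar t\,\Theta_\mu\phi+|t|^2\Theta_\mu^2\phi+\bar t^2(\cdots)+O(|t|^3|\phi|)$$
and $(\Theta_\mu^2\phi,\phi)=|\Theta_\mu\phi|^2$, which gives the formula.
\end{proof}

\section{Invariant functions on the moduli space}\label{invariant}

For a function $u$ on $M$, denote by $V_u$ its Hamiltonian vector field and by $\phi_u$ the $(1,0)$-part of $V_u$. We extend both notations $\C$-linearly to complex functions.

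\begin{defi}
A smooth function $u:M\to\R$ is \emph{stationary} if the quadratic differential $\langle\phi_u,\psi\rangle$ vanishes for every $\tau\in\calT$, every $\rho\in M$ and every $\psi\in H^{1,0}$.
\end{defi}

It is equivalent to ask that $\Theta_\mu\phi_u=0$ for all $\tau$ and $\mu$. Since $du=\pm\omega(V_u,\cdot)$, it is also equivalent to ask that $du$ vanish on all real tangent vectors whose $(0,1)$-part is of the form $\Pi(\mu\psi)$.

\begin{thm}\label{stationary}
Let $\Gamma'\subset\Gamma$ have finite index, and let $I\subset L^2(M,\R)$ be the space of $\Gamma'$-invariant functions. The stationary functions that belong to $I$ are dense in $I$.
\end{thm}

\begin{proof}
Set $\calE_\tau(u)=\int_M|V_u|_\tau^2$. Up to a constant, this is the Dirichlet form of the K\"ahler metric. Let $W\subset L^2(M,\R)$ be the completion of $C_c^\infty(M)$ for the norm $(\|u\|^2+\calE_\tau(u))^{1/2}$. By lemma \ref{expansion}, $W$ does not depend on $\tau$, and $\calE_\tau$ is a real-analytic family of bounded forms on $W$. Let $\Delta_\tau$ be the associated self-adjoint operator and let $G_\tau=(1+\Delta_\tau)^{-1}$. For $f\in I$, define
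$$\calF(\tau)=\min_{u\in W}\big(\|u-f\|^2+\calE_\tau(u)\big).$$
The minimum is attained at $G_\tau f$. Being obtained by inverting an analytic family of coercive forms, $G_\tau f\in W$ is real-analytic in $\tau$. The function $\calF$ is therefore real-analytic. It is $\Gamma'$-invariant, and $0\leq\calF\leq\|f\|^2$.

Let us compute its Levi form. Fix $\tau$ and $\mu$, and write
$$G_{\tau_t}f=u+tw+\bar t\bar w+O(|t|^2),\qquad w\in W\otimes\C.$$
We have $V_w=\phi_w+\overline{\phi_{\bar w}}$, so that
$$|\phi_w|^2-|\phi_{\bar w}|^2=i\,\omega(V_w,V_{\bar w}).$$
The right-hand side is a multiple of the Poisson bracket $\{w,\bar w\}$. Its integral vanishes for compactly supported functions, hence by density for $w$. Thus
\begin{equation}\label{stokes}
\int_M|\phi_w|^2=\int_M|\phi_{\bar w}|^2.
\end{equation}
Since $G_{\tau_t}f$ is a critical point of the quantity being minimized, replacing it by $u+tw+\bar t\bar w$ changes that quantity by $O(|t|^4)$. We now substitute $\phi=\phi_u+t\phi_w+\bar t\phi_{\bar w}$ in lemma \ref{expansion}. The form $(\Theta_\mu\,\cdot\,,\cdot)$ is symmetric and anti-linear in both variables, so the coefficient of $|t|^2$ in $\calF(\tau_t)$ is
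$$2\|w\|^2+\int_M\Big(|\phi_w|^2+|\phi_{\bar w}|^2-4\re(\Theta_\mu\phi_u,\phi_{\bar w})+2|\Theta_\mu\phi_u|^2\Big).$$
By (\ref{stokes}), this reads
\begin{equation}\label{levi}
\frac{\partial^2}{\partial t\,\partial\bar t}\Big|_{t=0}\calF(\tau_t)=2\|w\|^2+2\int_M|\phi_{\bar w}-\Theta_\mu\phi_u|^2.
\end{equation}

Hence $\calF$ is plurisubharmonic. The quotient of $\calT$ by a torsion-free subgroup of finite index in $\Gamma'$ is a smooth connected quasi-projective variety. A bounded plurisubharmonic function on such a variety extends to a smooth compactification, and is therefore constant. So (\ref{levi}) vanishes, and we get $w=0$ and $\Theta_\mu\phi_u=0$ almost everywhere, for all $\tau$ and $\mu$.

The first equality says that $G_\tau f$ does not depend on $\tau$. By equivariance, it is then $\Gamma'$-invariant. So the $G_\tau$ restrict to one and the same positive, injective, self-adjoint operator $G$ on $I$. The second equality says that every smooth element of $G(I)$ is stationary. The images of the spectral projections $1_{[\eps,1]}(G)$, $\eps>0$, have dense union in $I$. They are contained in $G^k(I)$ for every $k$, so they consist of smooth functions by elliptic regularity.
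\end{proof}

\begin{cor}\label{criterion}
If every stationary function on $M$ is constant, then the action of every subgroup of finite index in $\Gamma$ is weakly mixing.
\end{cor}

\begin{proof}
Apply the theorem to the group $U\times U$ and the manifold $M\times M$. A stationary function on $M\times M$ is stationary in each variable, hence constant.
\end{proof}

\section{Parabolic bundles and their spectral curves}\label{spectral}

From now on, and until subsection \ref{general}, we take $U=U(n)$ and assume that $\dim M>0$. Fix a complex structure on $C$, with canonical bundle $K$.

We use the Mehta--Seshadri correspondence \cite{MS,Biq}. It identifies $M$ with a smooth irreducible variety of stable parabolic bundles $E$, whose flag at $s_j$ has graded pieces of dimensions $m_{j,a}$. Let $\calA$ be the sheaf of endomorphisms of $E$ that preserve the flags. By stability, $H^0(\calA)=\C$. We have
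$$H^{0,1}=H^1(\calA)=T_EM,\qquad H^{1,0}=H^0(\calA^\vee\otimes K),$$
and $\Pi$ sends a compactly supported form to its Dolbeault class. The trace identifies $\calA^\vee\otimes K$ with the sheaf of sections of $\End E\otimes K(D)$ whose residues preserve the flags and vanish on the graded pieces. The complex dimension of $M$ is
$$d=d(\m)=1+\frac12\Big((2g-2+l)n^2-\sum_{j,a}m_{j,a}^2\Big).$$
We use the same formula for any \emph{type}, that is, any array of non-negative integers whose $l$ rows have the same positive sum, called its rank.

Call $E$ \emph{very stable} if it has no non-zero nilpotent Higgs field. The following is a parabolic version of a result of Laumon \cite{La}.

\begin{lem}\label{verystable}
The very stable bundles form a dense open subset of $M$.
\end{lem}

\begin{proof}
The other bundles form a closed subvariety, being the image of a closed subvariety of $\PP(T^*M)$. Suppose it is all of $M$. On a suitable small open set, we can then choose a holomorphic family of non-zero nilpotent Higgs fields $\phi$, such that the kernels of the $\phi^k$ are families of subbundles in constant relative position with the flags. Every class in $H^1(\calA)$ is then represented by a cocycle $\eta$ preserving these kernels. Such a cocycle satisfies $\tr(\phi\eta)=0$. By Serre duality $\phi=0$, a contradiction.
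\end{proof}

We fix a very stable $E$ for the rest of this section. Let $S$ be the total space of $K(D)$ and let $y$ be its tautological section. The residue identifies the fiber of $S$ over $s_j$ with $\C$. By a \emph{monic polynomial} of degree $n$ we mean an expression $y^n+a_1y^{n-1}+\dots+a_n$ with $a_k\in H^0(K(D)^k)$. It defines a curve in $S$.

Given complex numbers $\xi=(\xi_{j,a})$ with $\sum m_{j,a}\xi_{j,a}=0$, let $\calH_\xi$ be the set of sections $\psi$ of $\End E\otimes K(D)$ whose residues preserve the flags and act as $\xi_{j,a}$ on the graded pieces. Thus $\calH_0=H^{1,0}$. The obstruction to the existence of $\psi$ lies in $H^1(\calA^\vee\otimes K)=\C$ and equals $\sum m_{j,a}\xi_{j,a}$. So $\calH_\xi$ is an affine space of dimension $d$.

Let $P_\psi=\det(y-\psi)$. Its coefficients are homogeneous polynomial functions on the vector space $\bigcup_\xi\calH_\xi$. Their only common zero is $0$, because $E$ is very stable. Consequently \emph{the map $\psi\mapsto P_\psi$ is finite}.

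Let $\varpi:X\to C$ be the normalization of the reduced curve $\{P_\psi=0\}$. It may be disconnected, and its genus is by definition the sum of the genera of its components. Let $\lambda$ be the meromorphic $1$-form on $X$ given by $y$. Let $\calZ\subset\calA$ be the sheaf of sections commuting with $\psi$. It acts on the bundle $\ker(\varpi^*\psi-\lambda)$, and the trace divided by the rank defines a morphism of $\calO_C$-modules
\begin{equation}\label{trace}
\calZ\longrightarrow\varpi_*\calO_X.
\end{equation}
This morphism sends a polynomial in $\psi$ to the same polynomial in $\lambda$. Hence it is generically onto, and it is onto on $H^1$.

\begin{lem}\label{genus}
For any $\xi$ and for general $\psi\in\calH_\xi$, the curve $X$ has genus $d$. The morphism \emph{(\ref{trace})} is an isomorphism on $H^1$. Differentiating $\lambda$ over a fixed point of $C$ gives an isomorphism $T_\psi\calH_\xi\to H^0(K_X)$, $\dot\psi\mapsto\dot\lambda$.
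\end{lem}

\begin{proof}
The form $(f,f')\mapsto\tr(\psi[f,f'])$ on $\calA$ takes values in $K$ and has radical $\calZ$. It embeds $\calA/\calZ$ in $(\calA/\calZ)^\vee\otimes K$, so $\chi(\calA/\calZ)\leq-\chi(\calA/\calZ)$. Therefore $\chi(\calZ)\geq\chi(\calA)=1-d$. Since $h^0(\calZ)=1$, we obtain
$$h^1(\calO_X)\leq h^1(\calZ)\leq d.$$

Over a dense open subset of $\calH_\xi$, the curves $X$ form a smooth family, with constant ramification over $D$. On its total space, $\lambda$ is a $1$-form that is holomorphic away from $D$. Near a point over $D$, choose a coordinate $z$ along the fibers such that $z^k$ is a coordinate on $C$. Then $\lambda=(\text{constant})\,dz/z+(\text{holomorphic})$, so $d\lambda$ is holomorphic everywhere. Contracting $d\lambda$ with local lifts of $\dot\psi$ and restricting to $X$ gives $\dot\lambda$, which is therefore holomorphic.

A finite map is an immersion at a general point. So $\dot\psi\mapsto\dot\lambda$ is injective, and $d\leq h^0(K_X)$. All our inequalities are thus equalities.
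\end{proof}

Our aim is to describe the polynomials $P_\phi$, $\phi\in\calH_0$. We first treat the opposite case. Call $\xi$ \emph{generic} for $\m$ if the rational linear relations among the $\xi_{j,a}$ are exactly the multiples of $\sum m_{j,a}\xi_{j,a}=0$. The entries of each row of $\xi$ are then distinct. For a type $\m'$ of rank $n'$, let $B_\xi(\m')$ be the affine space, possibly empty, of monic polynomials of degree $n'$ having multiplicity at least $m'_{j,a}$ at each point $(s_j,\xi_{j,a})\in S$.

\begin{lem}\label{factors}
Let $\xi$ be generic for $\m$.
\begin{enumerate}
\item[(i)] Every non-constant monic factor of an element of $B_\xi(\m)$ belongs to $B_\xi(\m')$ for a type $\m'$ proportional to $\m$.
\item[(ii)] If $B_\xi(\m')$ contains an irreducible polynomial $Q$, then $\dim B_\xi(\m')$ and the geometric genus of $\{Q=0\}$ are at most $d(\m')$.
\end{enumerate}
\end{lem}

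\begin{proof}
(i) An element of $B_\xi(\m)$ restricts to $\prod_a(y-\xi_{j,a})^{m_{j,a}}$ over $s_j$. Its multiplicity at $(s_j,\xi_{j,a})$ therefore equals its order of vanishing along the fiber. Both numbers are additive, and the first never exceeds the second, so they also agree for every factor. A factor thus lies in some $B_\xi(\m')$. The residue theorem for its coefficient $a_1$ gives $\sum m'_{j,a}\xi_{j,a}=0$, and $\m'$ is proportional to $\m$.

(ii) Blow up the points $(s_j,\xi_{j,a})$. Let $F_j$ and $\hat X$ be the strict transforms of the fiber over $s_j$ and of $\{Q=0\}$. The canonical divisor of the blown-up surface is $-\sum F_j$, and it is disjoint from the integral curve $\hat X$. Hence the dualizing sheaf of $\hat X$ is $\calO(\hat X)|_{\hat X}$, of degree $\hat X^2=2d(\m')-2$. The arithmetic genus of $\hat X$ is therefore $d(\m')$. Differences of elements of $B_\xi(\m')$ have degree less than $n'$ in $y$, so they inject into the sections of this sheaf.
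\end{proof}

\begin{prop}\label{linear}
Let $\xi$ be generic for $\m$. There exist a type $\m'$ proportional to $\m$, of rank $n'$ and with $d(\m')=\dim B_\xi(\m')=d$, and integers $e\geq0$, $r\geq1$, such that
$$\{P_\phi:\phi\in\calH_0\}=\{y^e(y^{n'}+b)^r: b\in B\}.$$
Here $B=\bigoplus_kB_k\,y^{n'-k}$, and $B_k$ is the space of coefficients $a_k$ of those differences of elements of $B_\xi(\m')$ for which $a_1=\dots=a_{k-1}=0$.
\end{prop}

\begin{proof}
The residues of $\psi\in\calH_\xi$ are diagonalizable, so $y-\psi$ has corank $m_{j,a}$ at $(s_j,\xi_{j,a})$. Hence $P_\psi\in B_\xi(\m)$. We first show that
\begin{equation}\label{factorization}
P_\psi=P_0\,Q_\psi^r,\qquad Q_\psi\in B_\xi(\m'),
\end{equation}
where $P_0$ is a fixed monic polynomial, $Q_\psi$ is irreducible for general $\psi$, and $d(\m')=d$.

Write $\m=N\m_0$ with $\m_0$ primitive, and let $c=d(\m_0)-1$. Thus $d=N^2c+1$. The distinct irreducible factors of a general $P_\psi$ have types $N_1\m_0,\dots,N_s\m_0$ with $\sum N_i\leq N$. Lemmas \ref{genus} and \ref{factors} give
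$$N^2c+1\leq\sum_{i=1}^s(N_i^2c+1).$$
Suppose that $c\geq1$. Since $N^2\geq\sum N_i^2+s(s-1)$, this forces $s=1$, and then $N_1=N$. So $P_\psi$ is irreducible. Suppose now that $c=0$, so that $d=1$. By lemma \ref{genus}, exactly one factor has positive genus. The others satisfy $\dot\lambda=0$ and do not depend on $\psi$. This proves (\ref{factorization}) for general $\psi$, and hence for all $\psi$. The map $\psi\mapsto Q_\psi$ is finite, so $\dim B_\xi(\m')=d$ by lemma \ref{factors}.

Let $\eps\in\C^*$ act on polynomials by $a_k\mapsto\eps^ka_k$, and let $\vec B$ be the direction of $B_\xi(\m')$. As $\eps\to0$, the spaces $\eps\cdot\vec B$ converge in the Grassmannian to $B$. For $\phi\in\calH_0$ and $\psi\in\calH_\xi$ we have
$$P_{\phi+\eps\psi}=(\eps\cdot P_0)\,(\eps\cdot Q_{\psi+\phi/\eps})^r.$$
The left-hand side tends to $P_\phi$, and $\eps\cdot P_0$ tends to a power $y^e$. So the monic polynomial $\eps\cdot Q_{\psi+\phi/\eps}$ has a limit. It differs by an element of $\eps\cdot\vec B$ from $\eps\cdot Q_\psi$, which tends to $y^{n'}$. Thus $P_\phi=y^e(y^{n'}+b)^r$ with $b\in B$. The map $\phi\mapsto b$ is a finite map between vector spaces of dimension $d$, so it is onto.
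\end{proof}

\section{Ergodicity by means of the quadratic Hitchin flows}\label{main}

We keep the notation of proposition \ref{linear}. For $b=\sum b_ky^{n'-k}\in B$, set $q(b)=b_1^2-2b_2$, so that $\tr\phi^2=r\,q(b)$. The first two subsections show that stationary functions are constant when $q\neq0$. The third one determines when $q=0$.

\subsection{Density in the Jacobian}

For $\xi=0$, the form $\lambda$ is holomorphic on $X$. If the zero section of $S$ is a component of the general spectral curve, then it does not move, so it is rational by lemma \ref{genus}. We discard it, which changes neither $H^1$ nor the Jacobian, and we call $X_b$ the remaining curve.

\begin{prop}\label{density}
Assume that $q$ is not identically zero on $B$. For almost every $b\in B$, the subspace of $H^1(\calO_{X_b})$ formed by the classes $[\mu\lambda]$, where $\mu$ is a Beltrami differential on $\Sigma$, has dense image in $\Pic^0(X_b)$.
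\end{prop}

\begin{proof}
Let $S^\circ$ be the complement of the zero section, and define
$$\ev:S^\circ\to B^*,\qquad \ev_p(b)=(b/y^{n'})(p).$$
In $S^\circ$, our curve is the preimage of the affine hyperplane $\{b=-1\}$. By Bertini's theorem \cite[th\'eor\`eme 6.3]{Jo}, it is smooth for general $b$, and it is irreducible if the image of $\ev$ has dimension $2$. That image is not a point, since it is stable under scaling and $B\neq0$. Let $B^\circ\subset B$ be a dense Zariski-open set over which these properties hold, the $X_b$ form a smooth family $\mathcal X\to B^\circ$, and the map
\begin{equation}\label{KS}
B\to H^0(K_{X_b}),\qquad \dot b\mapsto\dot\lambda=-\frac{\dot b}{\partial_y(y^{n'}+b)},
\end{equation}
is an isomorphism (lemma \ref{genus}). Writing $\Tr$ for the trace from $X_b$ to $C$, we have
$$\Tr\dot\lambda=-\dot b_1,\qquad \Tr\lambda^2=q(b),\qquad 2\Tr(\lambda\dot\lambda)=dq_b(\dot b).$$

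A real subspace has dense image in $H^1(X_b,\R)/H^1(X_b,\Z)$ unless it is orthogonal, for the cup product, to a non-zero rational class $c$. For our subspace, orthogonality means that $\int\mu\Tr(\lambda c^{1,0})=0$ for all $\mu$, that is,
\begin{equation}\label{resonance}
\Tr(\lambda\,c^{1,0})=0.
\end{equation}
For a flat family of classes $c$, this is a real-analytic condition on the universal cover of $B^\circ$. It holds either identically or on a null set. The classes for which it holds identically form a monodromy-invariant subspace $\mathbb W\subset H^1(X_b,\Q)$. As there are countably many classes, it suffices to prove that $\mathbb W=0$.

\medskip
\noindent\emph{First case: the image of $\ev$ is a curve.} Each component $X_i$ of $X_b$ is a component of a fiber of $\ev$, and nearby fibers are obtained from it by scaling. So when $b$ varies, $X_i$ is only rescaled by a factor $t_i$. By (\ref{KS}), $H^0(K_{X_i})$ is then spanned by the restriction $\lambda_i\neq0$ of $\lambda$, and the $t_i$ are local coordinates on $B$.

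Let $q_i=\Tr\lambda_i^2$. At least one $q_i$ is non-zero. The variety $\{(p,b):\ev_p(b)=-1\}$ is an affine bundle over an open subset of $S^\circ$, hence irreducible. So monodromy permutes the $X_i$ transitively, and all $q_i$ are non-zero. If $c\in\mathbb W$ and $c^{1,0}=\sum\kappa_i\lambda_i$, then (\ref{resonance}) gives $\sum t_i\kappa_iq_i=0$ for all $t$ near $(1,\dots,1)$. Hence $c=0$.

\medskip
\noindent\emph{Second case: the image of $\ev$ is a surface.} Now $X_b$ is connected, of genus $d\geq2$. Write $H^1(X_b,\Q)=\varpi^*H^1(C,\Q)\oplus\mathbb V$ with $\mathbb V=\ker\varpi_*$. We claim that $\mathbb V$ is zero or irreducible under monodromy.

We use three results of Deligne \cite[3.2.17, 4.1.1, 4.2.6]{De}. The classes in $H^2$ of a smooth variety that extend to a smooth compactification form the subspace $W_2H^2$, which does not depend on the compactification. In a smooth projective family, every monodromy-invariant class on a fiber extends to a smooth compactification of the total space. The monodromy of such a family is semisimple. The first result implies that $W_2H^2$ maps onto $W_2H^2$ under restriction to a Zariski-open subset, and under pull-back to an affine bundle.

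Let $Y=\mathcal X\times_{B^\circ}\mathcal X$. Let $O\subset S^\circ\times S^\circ$ be the open set of pairs $(p,p')$ such that $\ev_p$ and $\ev_{p'}$ are linearly independent. The variety
$$Y'=\{(p,p',b)\in O\times B^\circ:\ \ev_p(b)=\ev_{p'}(b)=-1\}$$
is open in $Y$, and it is also open in an affine bundle over $O$. Since $O$ is open in a vector bundle over $C\times C$, every class in $W_2H^2(Y')$ comes from $C\times C$. Consequently, a monodromy-invariant class in $H^2(X_b\times X_b,\Q)$ is the sum of a class coming from $C\times C$ and of a combination of curves lying outside $Y'$.

By (\ref{KS}), the map $p\mapsto[\ev_p]$ agrees with the canonical map of $X_b$ outside a finite set. So each of these curves is horizontal, vertical, the diagonal, or the graph of the hyperelliptic involution if there is one. As correspondences, they act on $H^1(X_b)$ by $0$, $0$, $1$ and $-1$. Classes coming from $C\times C$ act by $0$ on $\mathbb V$. An endomorphism of $\mathbb V$ commuting with monodromy, extended by zero, is given by an invariant class. It is therefore scalar, and the claim follows by semisimplicity.

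Suppose that $0\neq\mathbb V\subset\mathbb W$. Then $n'\geq2$. The forms $c^{1,0}$, $c\in\mathbb V$, span the subspace $\{\dot b_1=0\}$, on which $dq_b(\dot b)=-2\dot b_2$. So $B_2=0$. If $g=0$, then $B_1\subset H^0(K)=0$, and we get $q=0$, which is excluded. If $g\geq1$, take $\phi=\theta\cdot\mathrm{Id}$ with $0\neq\theta\in H^0(K)$. It corresponds to $y^{n'}+b=(y-\theta)^{n'}$, so $\theta^2\in B_2$, again a contradiction.

Thus $\mathbb W\cap\mathbb V=0$, and $\varpi_*$ embeds $\mathbb W$ in $H^1(C,\Q)$. So monodromy is trivial on $\mathbb W$. Being irreducible of even dimension, or zero, $\mathbb V$ has no non-zero invariant vector. Hence $\mathbb W\subset\varpi^*H^1(C,\Q)$. For $c=\varpi^*c_0$, condition (\ref{resonance}) reads $b_1c_0^{1,0}=0$. Since the fields $\theta\cdot\mathrm{Id}$ show that $B_1=H^0(K)$, this gives $c_0=0$.
\end{proof}

\subsection{Stationary functions are constant}\label{flows}

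\begin{prop}\label{constant}
Let $E$ be very stable, and suppose that $\tr\phi^2\neq0$ for some Higgs field $\phi$ on $E$. Then every stationary function $u$ satisfies $du=0$ at $E$.
\end{prop}

\begin{proof}
Choose $\phi\in\calH_0$ satisfying the conclusions of lemma \ref{genus} and of proposition \ref{density}, and at which $\phi\mapsto P_\phi$ is an immersion. Let $\calR\subset\calZ$ be the $\calO_C$-algebra generated by $\phi(K(D)^{-1})$. It is central in $\calZ$, and $X$ is the normalization of the reduced curve underlying $\Spec\calR$.

The connected algebraic group $J=\Pic^0(\Spec\calR)$ has Lie algebra $H^1(\calR)$. For $L\in J$, let $E_L=L\otimes_\calR E$. This bundle is obtained by regluing $E$ with a cocycle of invertible sections of $\calR$. So it inherits the flags, the Higgs field $\phi$ and the action of $\calZ$, and it has the same degree as $E$. It is stable for $L$ in a Zariski-open neighborhood $J^\circ$ of the identity. The differential at $L$ of the resulting map $J^\circ\to M$ is the composition
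\begin{equation}\label{differential}
H^1(\calR)\to H^1(\calZ)\to H^1(\calA_L),
\end{equation}
where $\calA_L$ is the sheaf of flag-preserving endomorphisms of $E_L$.

Let $\mathfrak a\subset H^1(\calR)$ be the preimage of $\{[\mu\lambda]\}\subset H^1(\calO_X)$. By lemma \ref{genus}, $\mathfrak a$ is spanned by the kernel of $H^1(\calR)\to H^1(\calZ)$ and by the classes $[\mu\phi]$. The map (\ref{differential}) kills the former. It sends the latter to the classes $\Pi(\mu\phi)$ at $E_L$, on which $du$ vanishes. The function $\tilde u(L)=u(E_L)$ is therefore killed by the invariant vector fields in $\mathfrak a$.

The set $\mathfrak a\cap\exp^{-1}(J^\circ)$ is the complement of a proper analytic subset of a complex vector space, so it is connected. Hence $\tilde u$ is constant on $\exp(\mathfrak a)\cap J^\circ$. The subgroup $\exp(\mathfrak a)$ contains the identity component of the kernel of the surjection $J\to\Pic^0(X)$, and its image is dense by proposition \ref{density}. It is thus dense in $J$, and $\tilde u$ is constant.

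It remains to see that (\ref{differential}) is onto at the identity. By Serre duality, the annihilator of its image consists of the $\psi\in\calH_0$ such that $\tr(\phi^k\psi)=0$ for all $k\geq0$. This is the kernel of the differential of $\phi\mapsto P_\phi$, which is zero.
\end{proof}

\begin{proof}[Proof of theorem \ref{B} (i)]
If $g\geq1$, the field $\theta\cdot\mathrm{Id}$, with $0\neq\theta\in H^0(K)$, satisfies the hypothesis of proposition \ref{constant}. By lemma \ref{verystable}, stationary functions are constant, and corollary \ref{criterion} gives the result for $U(n)$.

Now let the $\calC_j$ lie in $SU(n)$, and let $M'$ be the manifold attached to $SU(n)$. Tensor product gives a covering $M'\times\Hom(\pi_1C,U(1))\to M$, whose group is the finite group of characters of order dividing $n$. If $u$ is stationary on $M'$, so are its translates under this group, and so are their symmetric polynomials. The latter descend to stationary functions on $M$, because $\mathfrak{su}(n)$ is orthogonal to the center. They are therefore constant. So $u$ takes finitely many values and is constant, and corollary \ref{criterion} applies again.
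\end{proof}

\subsection{Three-point types}

We now take $C=\PP^1$, with a coordinate $x$ such that $\infty\notin D$. The coefficient $a_1$ is determined by its residues, so it is constant on each $B_\xi(\m)$. In the notation of proposition \ref{linear}, $q$ therefore vanishes identically if and only if $a_2$ is constant on $B_\xi(\m')$.

\begin{prop}\label{katz}
Let $\m$ be a type with $d(\m)\geq1$, let $\xi$ be generic for $\m$, and assume that $B_\xi(\m)\neq\emptyset$. Then Katz's algorithm produces no negative entry, and $a_2$ is constant on $B_\xi(\m)$ if and only if $\m$ is a three-point type.
\end{prop}

\begin{proof}
We first translate the statement into linear algebra. Consider tuples $(A_1,\dots,A_l)$ of diagonalizable matrices with sum zero, where $A_j$ has eigenvalues $\xi_{j,a}$ with multiplicities $m_{j,a}$. Set $\psi=\sum A_j\,dx/(x-s_j)$. As before, $P_\psi\in B_\xi(\m)$.

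Conversely, every $Q\in B_\xi(\m)$ arises in this way. Using lemma \ref{factors} and direct sums, we may assume that $Q$ is irreducible. Let $\varpi:X\to\PP^1$ be the normalization of its curve, and let $L$ be a line bundle on $X$ without cohomology. Then $\varpi_*L=\calO(-1)^n$, and multiplication by $y$ is a matrix $\psi$ of logarithmic forms with $P_\psi=Q$. The strict transform of the curve does not meet $F_j$, so $\prod_a(y-\xi_{j,a})$ is divisible by $x-s_j$ on $X$. The residues of $\psi$ are therefore diagonalizable.

Number the entries so that $m_{j,1}$ is the largest of its row, and set $Y_j=A_j-\xi_{j,1}$. Up to a term that does not depend on the tuple, $\tr\psi^2=a_1^2-2a_2$ is equal to
\begin{equation}\label{gaudin}
\sum_{i\neq j}\frac{\tr(Y_iY_j)}{(x-s_i)(x-s_j)}\,dx^2.
\end{equation}
We argue by induction on the rank $n$, and distinguish three cases.

\medskip
\noindent\emph{At most three rows are non-central.} At most three of the $Y_j$ are non-zero, say $Y_1,Y_2,Y_3$, and their sum is a fixed scalar. Then $\tr(Y_1+Y_2)^2$ is constant, and so is $\tr(Y_1Y_2)$. By symmetry, (\ref{gaudin}) is constant.

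\medskip
\noindent\emph{At least four rows are non-central and $\delta>0$.} We apply additive middle convolution \cite{DR}. By genericity, no sum $\sum_j\xi_{j,a_j}$ vanishes. In particular $c=\sum_j\xi_{j,1}\neq0$.

The space $V=\bigoplus_j\mathrm{im}\,Y_j$ has dimension $2n-\delta$. The maps $p=(Y_j)_j:\C^n\to V$ and $s:V\to\C^n$, the sum, satisfy $sp=-c$. So $\Phi=ps$ is diagonalizable, with eigenvalues $-c$ and $0$ of multiplicities $n$ and $n-\delta$. We can therefore write
$$\Phi+c=p's',\qquad p':\C^{n-\delta}\to V,\quad s':V\to\C^{n-\delta},\quad s'p'=c.$$
Let $p'_j,s'_j$ be the components of these maps and let $Y'_j=s'_jp'_j$. The diagonal block $p'_js'_j=\Phi_{jj}+c$ is diagonalizable, with eigenvalues $\xi_{j,a}-\xi_{j,1}+c\neq0$ for $a\geq2$. Hence $Y'_j$ is diagonalizable with these eigenvalues and with a kernel of dimension $m_{j,1}-\delta$. In particular $m_{j,1}\geq\delta$, and $n>\delta$.

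The matrices $A'_j=Y'_j-\xi_{j,1}$ have sum zero. Their type is the type $\m^*$ produced by one step of the algorithm, and their eigenvalues are
$$\xi^*_{j,1}=-\xi_{j,1},\qquad \xi^*_{j,a}=\xi_{j,a}-2\xi_{j,1}+c\quad(a\geq2).$$
The map $\xi\mapsto\xi^*$ is an integral linear involution. So the relations among the $\xi^*_{j,a}$ form a line, which is spanned by the trace relation, and $\xi^*$ is generic for $\m^*$. Also, $2d(\m^*)-2d(\m)=2\delta\big(\sum m_{j,1}-(l-2)n\big)-2\delta^2=0$. For $i\neq j$ we have
$$\tr(Y'_iY'_j)=\tr(\Phi_{ij}\Phi_{ji})=\tr(Y_iY_j).$$
The same construction, performed with the numbers $\xi^*_{j,1}$ (even those of multiplicity zero), turns any tuple for $(\m^*,\xi^*)$ into a tuple for $(\m,\xi)$. So (\ref{gaudin}) takes the same values for the two pairs, and we conclude by induction.

\medskip
\noindent\emph{At least four rows are non-central and $\delta\leq0$.} We must show that $a_2$ is not constant. A scalar $A_j$ can be removed and added to another matrix of the tuple. This affects neither (\ref{gaudin}), nor $\delta$, nor $d$, nor genericity. So we assume that $l\geq4$ and that no row is central. We have
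$$2d(\m)-2=(l-2)n^2-\sum m_{j,a}^2\geq-n\delta\geq0.$$

If $d(\m)=1$, then $\delta=0$ and each row has equal entries. As $m_{j,1}\leq n/2$, this forces $l=4$ and all rows equal to $(n/2,n/2)$. Consider the polynomials $y^2+a_1y+a_2$ with roots $\xi_{j,1},\xi_{j,2}$ over $s_j$. They exist because $\sum\xi_{j,a}=0$. Their coefficient $a_2\in H^0(\calO(4))$ is subject to four conditions only, so it varies. Their $(n/2)$-th powers lie in $B_\xi(\m)$, and we are done.

Let now $d(\m)\geq2$. By lemma \ref{factors}, we may replace $\m$ by the proportional type of an irreducible factor of some element of $B_\xi(\m)$, since we can vary this factor and keep the cofactor fixed. So we assume that $B_\xi(\m)$ contains an irreducible polynomial.

Compactify $S$ by a section at infinity $H$, and blow up the points $(s_j,\xi_{j,a})$. On the resulting rational surface $\bar S$, with the notation of lemma \ref{factors}, we have
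$$-K_{\bar S}=2H+\sum F_j,\qquad H^2=2-l\leq-2,\qquad F_j^2\leq-2.$$
The integral curve $\hat X$ is disjoint from $H$ and the $F_j$. It is nef and big, since $\hat X^2=2d(\m)-2>0$. The divisor $N=K_{\bar S}+\hat X$ has sections, because $\chi(N)=d(\m)$ and $h^2(N)=0$.

We claim that $N$ is nef. Let $Z$ be an integral curve with $N\cdot Z<0$. Then $Z^2<0$ and $K_{\bar S}\cdot Z<0$, so $Z^2=K_{\bar S}\cdot Z=-1$ and $\hat X\cdot Z=0$. The curve $Z$ is neither $H$ nor one of the $F_j$. So it is disjoint from $H$, it meets one $F_i$ once, and it is disjoint from the other $F_j$. It is not an exceptional curve of the blow-up, since those meet $\hat X$. Hence $Z$ is the strict transform of a curve in $S$ of some degree $k\geq1$ over $\PP^1$. Its multiplicities $k_{j,a}\geq0$ satisfy $\sum_ak_{j,a}=k$ for $j\neq i$, and $\sum_ak_{i,a}=k-1$. Then
$$\hat X\cdot Z=(l-2)nk-\sum m_{j,a}k_{j,a}\geq-k\delta+m_{i,1}>0,$$
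a contradiction.

The $\Q$-divisor $\hat X-H-\frac12\sum F_j$ is numerically equal to $\frac12(\hat X+N)$, so it is nef and big. Its fractional part has smooth support, and its round-up is $\hat X-H$. The Kawamata--Viehweg vanishing theorem \cite[theorem 9.1.18]{Laz} gives $H^1(\bar S,N-H)=0$. Since $N\cdot H=l-4\geq0$, some section of $N$ does not vanish identically on $H$. Multiplying it by the equation of $2H+\sum F_j$, we obtain a section of $\calO(\hat X)$ that vanishes to order exactly two along $H$. This is a polynomial $\dot a_2y^{n-2}+\dots+\dot a_n$ with $\dot a_2\neq0$ and with the required multiplicities. So $a_2$ is not constant on $B_\xi(\m)$.
\end{proof}

\subsection{The dichotomy in genus zero}\label{dichotomy}

\begin{proof}[Proof of theorem \ref{A}]
Katz's algorithm commutes with scaling, so the type $\m'$ of proposition \ref{linear} is a three-point type if and only if $\m$ is. By proposition \ref{katz}, for every complex structure and every very stable $E$, the map $\phi\mapsto\tr\phi^2$ vanishes identically on $\calH_0$ if and only if $\m$ is a three-point type. Part (ii) now follows from proposition \ref{constant}, lemma \ref{verystable} and corollary \ref{criterion}.

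Suppose that $\m$ is a three-point type. By polarization and continuity, all the operators $\Theta_\mu$ vanish. By lemma \ref{expansion}, the Hodge norm of a tangent vector to $M$ does not depend on $\tau$.

Let $\gamma$ be a simple closed curve and write $\rho(\gamma)=\exp\eta$. Let $\rho_t$ be obtained from $\rho$ by conjugating its restriction to one side of $\gamma$ by $\exp(t\eta)$. Then $\rho_1$ is the image of $\rho$ under the Dehn twist along $\gamma$. As long as $\rho_t$ is irreducible, the velocity of this path is the class of $\eta\,d\chi$, where $\chi$ goes from $0$ to $1$ across an annulus around $\gamma$. We can choose $\tau$ so that this annulus has arbitrarily large modulus, and then choose $\chi$ with arbitrarily small energy. So the velocity has norm zero. The set of $t$ such that $[\rho_t]=[\rho]$ is therefore open and closed, and the Dehn twist fixes $[\rho]$. Since Dehn twists generate $\Gamma$, this proves (i).

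Finally, assume that at least four rows are non-central. If $\delta\leq0$, the algorithm stops at once. If one row is $(1,\dots,1)$, it keeps this form, and $\delta=1$ at each step because no entry becomes negative. A non-central row can then become central only if it is $(1,1)$. This would lead to $n=1$ and $d=0$, whereas $d$ is preserved. In both cases, $\m$ is not a three-point type.
\end{proof}

\begin{rk}
The theorems also describe the invariant functions on the other strata of $\Mod$, and so cover the case where $M$ is empty. A stratum consists of direct sums $\bigoplus\rho_i^{\oplus k_i}$, with the $\rho_i$ distinct and varying in spaces $M_i$ of irreducible representations. Up to a null set, it is a finite quotient of $\prod M_i$. A product of weakly mixing actions is ergodic. Hence the invariant functions are exactly the functions of those $\rho_i$ for which $M_i$ falls under theorem \ref{A} (i). In positive genus, every stratum is ergodic.
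\end{rk}

Here is an example of case (i) with no central class. The type
$$\m=\big((4,1,1),\ (4,1,1),\ (4,1,1),\ (3,3)\big)$$
has $d=1$ and $\delta=3$. It reduces to $\big((1,1,1),(1,1,1),(1,1,1),(3)\big)$, so it is a three-point type. Let us check that it occurs.

Take a general triple of Hermitian $3\times3$ matrices with sum zero. Subtracting from each its least eigenvalue and rescaling, we obtain an irreducible triple $p_j^*p_j$ with sum $1$, where $p_j:\C^3\to\C^2$. The map $p=(p_j):\C^3\to\C^6$ is an isometry. Let $e_j$ be the three coordinate projections of $\C^6=(\C^2)^3$, and set
$$\Phi=1+pp^*,\qquad A_j=\Phi^{1/2}e_j\Phi^{1/2}\quad(j\leq3),\qquad A_4=-\Phi.$$
These Hermitian matrices have type $\m$ and sum zero. An endomorphism commuting with them commutes with $pp^*$ and with the $e_j$. It is thus scalar on $p(\C^3)$, by irreducibility of the triple, and hence on $\sum e_jp(\C^3)=\C^6$. It follows that the map
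$$(k_1,\dots,k_4)\mapsto\frac1{i\eps}\log\prod_j\exp(i\eps\,k_jA_jk_j^{-1}),$$
from $U(6)^4$ to traceless Hermitian matrices, extends at $\eps=0$ to a submersion near $k_j=1$. For small $\eps>0$, the implicit function theorem gives irreducible solutions of $u_1u_2u_3u_4=1$ with $u_j$ conjugate to $\exp(i\eps A_j)$.

\subsection{The group generated by the anti-symplectic involutions}\label{lagr}

We return to the first question of the introduction. In terms of the partial products $w_j=u_j\cdots u_l$, the involution of \cite{Sch} is $\beta:(w_j)_j\mapsto(w_j^t)_j$. It is defined for any ordering of the classes $\calC_j$. The braid group acts on tuples by changing the system of generators of $\pi$. Its $j$-th generator $\varsigma_j$ changes only $w_{j+1}$, into $w_jw_{j+1}^{-1}w_{j+2}$, where $w_{l+1}=1$. For each braid $b$, the map $b\beta b^{-1}$ induces an anti-symplectic involution $\hat\beta_b$ of $M$. Its fixed points are the representations that are Lagrangian for the corresponding system of generators.

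\begin{cor}
If $\m$ is a three-point type, all the involutions $\hat\beta_b$ of $M$ coincide. Otherwise, the action on $M$ of the group they generate is weakly mixing.
\end{cor}

\begin{proof}
Transposition reverses products, so $\beta\varsigma_j\beta=\varsigma_j^{-1}$. Hence $\hat\beta_{b\varsigma_j}\hat\beta_b$ is the action of $b\varsigma_j^2b^{-1}$. These elements generate the pure braid group, which maps onto $\Gamma$. Both statements now follow from theorem \ref{A}.
\end{proof}

\subsection{The case of a simply connected compact Lie group}\label{general}

For regular conjugacy classes, stationary functions can be determined without spectral curves.

\begin{proof}[Proof of theorem \ref{B} (ii)]
Fix a complex structure, and write $\mathfrak g=\mathfrak u\otimes\C=\mathfrak n^-\oplus\mathfrak t\oplus\mathfrak n^+$. By the Mehta--Seshadri correspondence for principal bundles \cite{TW}, $M$ parametrizes an open family of $U^\C$-bundles on $\PP^1$ with a Borel reduction at each $s_j$. As $U$ is simply connected, the general such bundle is trivial. The reductions are then given by nilradicals $\mathfrak n_1,\dots,\mathfrak n_l$ of Borel subalgebras, and
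$$H^{1,0}=\Big\{\sum_jA_j\frac{dx}{x-s_j}\ :\ A_j\in\mathfrak n_j,\ \sum_jA_j=0\Big\}.$$
Consider the following condition: $\sum\mathfrak n_j=\mathfrak g$, and no non-zero element of this space is pointwise orthogonal to all of it. It is Zariski-open in $(\mathfrak n_1,\dots,\mathfrak n_l)$. If it holds once, it holds on a dense subset of $M$. Stationary functions are then constant, and corollary \ref{criterion} applies.

Choose root vectors $e_\alpha\in\mathfrak n^+$ and $f_\alpha\in\mathfrak n^-$, and let $e$ and $f$ be their sums over the simple roots. Take
$$\mathfrak n_1=\exp(\eps\ad e)\,\mathfrak n^-,\quad \mathfrak n_2=\mathfrak n^-,\quad \mathfrak n_3=\exp(\eps\ad f)\,\mathfrak n^+,\quad \mathfrak n_j=\mathfrak n^+\ \ (j\geq4).$$
Regard the sum as a map $(\mathfrak n^-)^2\oplus(\mathfrak n^+)^{l-2}\to\mathfrak g$, and divide its $\mathfrak t$-component by $\eps$. As $\eps\to0$, it tends to
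$$(A_j)_j\mapsto\Big(A_1+A_2,\ \big([e,A_1]+[f,A_3]\big)_{\mathfrak t},\ \sum_{j\geq3}A_j\Big),$$
which is onto since $l\geq4$. So the kernels converge to the kernel $V$ of this limit, and it suffices to show that the pairing has no radical on $V$.

The space $V$ is the orthogonal sum, over the positive roots, of spaces $V_\alpha$ of forms $\phi_-f_\alpha+\phi_+e_\alpha$. Here $\phi_-$ is a logarithmic form with poles in $\{s_1,s_2\}$ and $\phi_+$ is one with poles in $\{s_3,\dots,s_l\}$. When $\alpha$ is simple, they are subject to $\res_{s_1}\phi_-=\res_{s_3}\phi_+$. Each $V_\alpha$ contains an element $\psi$ with $\psi_-\neq0$ and $\psi_+\neq0$. An element $\phi$ of the radical of $V_\alpha$ satisfies $\phi_-\phi_+=0$ and $\phi_-\psi_++\phi_+\psi_-=0$, so it is zero.
\end{proof}

For general compact groups, we do not treat genus one, nor non-regular classes in genus zero. Theorem \ref{stationary} holds in those cases, and reduces ergodicity to the determination of the stationary functions.

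\begin{thebibliography}{GHJW97}

\bibitem[AMM98]{AMM} A.~Alekseev, A.~Malkin and E.~Meinrenken. Lie group valued moment maps. \emph{J. Differential Geom.}, 48:445--495, 1998.

\bibitem[AW98]{AW} S.~Agnihotri and C.~Woodward. Eigenvalues of products of unitary matrices and quantum Schubert calculus. \emph{Math. Res. Lett.}, 5:817--836, 1998.

\bibitem[Ban26]{Ba} I.~Banerjee. Monodromy action on character varieties for Lefschetz pencils. arXiv:2608.01700.

\bibitem[Bel01]{Be} P.~Belkale. Local systems on $\PP^1\setminus S$ for $S$ a finite set. \emph{Compositio Math.}, 129:67--86, 2001.

\bibitem[Ber09]{Ber} B.~Berndtsson. Curvature of vector bundles associated to holomorphic fibrations. \emph{Ann. of Math.}, 169:531--560, 2009.

\bibitem[Biq91]{Biq} O.~Biquard. Fibr\'es paraboliques stables et connexions singuli\`eres plates. \emph{Bull. Soc. Math. France}, 119:231--257, 1991.

\bibitem[BNR89]{BNR} A.~Beauville, M.S. Narasimhan and S.~Ramanan. Spectral curves and the generalised theta divisor. \emph{J. Reine Angew. Math.}, 398:169--179, 1989.

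\bibitem[CG92]{CG} C.~Ciliberto and G.~van der Geer. On the Jacobian of a hyperplane section of a surface. In \emph{Classification of irregular varieties}, Lecture Notes in Math. 1515. Springer, 1992.

\bibitem[Che11]{Ch} T.~Chen. The associated map of the nonabelian Gauss--Manin connection. arXiv:1107.2057.

\bibitem[CMS26]{CMS} D.~Chasteen-Boyd, S.~Maloni and S.~Schlich. Dynamics and geometry of character varieties for surface groups. arXiv:2607.06473.

\bibitem[DDP18]{DDP} D.-E. Diaconescu, R.~Donagi and T.~Pantev. BPS states, torus links and wild character varieties. \emph{Comm. Math. Phys.}, 359:1027--1078, 2018.

\bibitem[Del71]{De} P.~Deligne. Th\'eorie de Hodge, II. \emph{Publ. Math. IH\'ES}, 40:5--57, 1971.

\bibitem[DR00]{DR} M.~Dettweiler and S.~Reiter. An algorithm of Katz and its application to the inverse Galois problem. \emph{J. Symbolic Comput.}, 30:761--798, 2000.

\bibitem[For02]{Fo} G.~Forni. Deviation of ergodic averages for area-preserving flows on surfaces of higher genus. \emph{Ann. of Math.}, 155:1--103, 2002.

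\bibitem[FW06]{FW} E.~Falbel and R.~Wentworth. Eigenvalues of products of unitary matrices and Lagrangian involutions. \emph{Topology}, 45, 2006.

\bibitem[GHJW97]{GHJW} K.~Guruprasad, J.~Huebschmann, L.~Jeffrey and A.~Weinstein. Group systems, groupoids, and moduli spaces of parabolic bundles. \emph{Duke Math. J.}, 89:377--412, 1997.

\bibitem[GLX19]{GLX} W.M. Goldman, S.~Lawton and E.Z. Xia. The mapping class group action on $SU(3)$-character varieties. arXiv:1909.10968.

\bibitem[Gol97]{Go} W.M. Goldman. Ergodic theory on moduli spaces. \emph{Ann. of Math.}, 146:475--507, 1997.

\bibitem[GX09]{GX} W.M. Goldman and E.Z. Xia. Ergodicity of mapping class group actions on $SU(2)$-character varieties. arXiv:0901.1402.

\bibitem[HF07]{HF} Y.~Haraoka and G.~Filipuk. Middle convolution and deformation for Fuchsian systems. \emph{J. London Math. Soc.}, 76:438--450, 2007.

\bibitem[Hit90]{Hi} N.J. Hitchin. Flat connections and geometric quantization. \emph{Comm. Math. Phys.}, 131:347--380, 1990.

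\bibitem[Jou83]{Jo} J.-P. Jouanolou. \emph{Th\'eor\`emes de Bertini et applications}. Birkh\"auser, 1983.

\bibitem[Kat96]{Ka} N.M. Katz. \emph{Rigid local systems}. Princeton University Press, 1996.

\bibitem[Lau88]{La} G.~Laumon. Un analogue global du c\^one nilpotent. \emph{Duke Math. J.}, 57:647--671, 1988.

\bibitem[Laz04]{Laz} R.~Lazarsfeld. \emph{Positivity in algebraic geometry, II}. Springer, 2004.

\bibitem[LL24]{LL} A.~Landesman and D.~Litt. Canonical representations of surface groups. \emph{Ann. of Math.}, 199:823--897, 2024.

\bibitem[LL25]{Lee} J.C. Lee and S.~Lee. Relative spectral correspondence for parabolic Higgs bundles and Deligne--Simpson problem. arXiv:2509.08527.

\bibitem[MS80]{MS} V.B. Mehta and C.S. Seshadri. Moduli of vector bundles on curves with parabolic structures. \emph{Math. Ann.}, 248:205--239, 1980.

\bibitem[PX02]{PX1} D.~Pickrell and E.Z. Xia. Ergodicity of mapping class group actions on representation varieties, I. Closed surfaces. \emph{Comment. Math. Helv.}, 77:339--362, 2002.

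\bibitem[PX03]{PX2} D.~Pickrell and E.Z. Xia. Ergodicity of mapping class group actions on representation varieties, II. Surfaces with boundary. \emph{Transform. Groups}, 8:397--402, 2003.

\bibitem[Sch07]{Sch} F.~Schaffhauser. Representations of the fundamental group of an $l$-punctured sphere generated by products of Lagrangian involutions. \emph{Canad. J. Math.}, 59:845--879, 2007.

\bibitem[SL91]{SL} R.~Sjamaar and E.~Lerman. Stratified symplectic spaces and reduction. \emph{Ann. of Math.}, 134:375--422, 1991.

\bibitem[Tol12]{To} D.~Toledo. Hermitian curvature and plurisubharmonicity of energy on Teichm\"uller space. \emph{Geom. Funct. Anal.}, 22:1015--1032, 2012.

\bibitem[TW03]{TW} C.~Teleman and C.~Woodward. Parabolic bundles, products of conjugacy classes and Gromov--Witten invariants. \emph{Ann. Inst. Fourier}, 53:713--748, 2003.

\bibitem[Zuc79]{Zu} S.~Zucker. Hodge theory with degenerating coefficients: $L_2$ cohomology in the Poincar\'e metric. \emph{Ann. of Math.}, 109:415--476, 1979.

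\end{thebibliography}

\end{document}
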